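# Thompson's groups F and T are combable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct synchronous bounded combings of linear length on Thompson's groups $F$ and $T$, and on the Higman–Thompson groups $F_n$ and $T_n$. It follows that their filling functions are Euclidean in every dimension, which answers a question of Zaremsky for $F$ and $T$. It also follows that their asymptotic cones are contractible.

## 1. Introduction

Let $G$ be a finitely generated group with word length $|\cdot|$ and word metric $\operatorname{dist}$. A *linear combing* of $G$ is a family of paths $\sigma_g:\mathbb N\to G$ such that, for some integer $K$, we have $\sigma_g(0)=1$, $\sigma_g(t)=g$ for $t\ge K|g|$, and
$$\operatorname{dist}(\sigma_g(t),\sigma_{g'}(t'))\le K\big(\operatorname{dist}(g,g')+|t-t'|\big).$$
In the terminology of [1, 3], this is a synchronous bounded combing with linear length function. Every automatic group has one. Whether $F$ is automatic is a long-standing question [10], and the geometric part of that question is whether $F$ is synchronously combable.

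**Previous results.**

- Funar and Kapoudjian [14] proved that $T$ is *asynchronously* combable.
- Cleary, Hermiller, Stein and Taback [7] gave $F$ a tame combing, a notion with no fellow-travelling requirement.
- Guba [17] proved that $F$ has quadratic Dehn function. Zhang and Migliorini proved the same for $F_n$ and $T_n$ respectively (see [20, §1]).
- Zaremsky [23, Problem 2.5] asked whether the higher Dehn functions of $F$, $T$ and $V$ are those of Euclidean space. The best result so far is due to Weis [20], who proved that they are polynomially bounded.

**New results.** Let $n\ge2$, and recall that $F=F_2$ and $T=T_2$.

**Theorem A.** *The groups $F_n$ and $T_n$ have linear combings.*

Write $\mathrm{FV}^{k+1}$ for the function measuring fillings of integral $k$-cycles by chains, and $\delta^k$ for the one measuring fillings of $k$-spheres by balls.

**Theorem B.** *For $G=F_n$ or $T_n$ and every $k\ge1$,*
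$$\mathrm{FV}^{k+1}_G(v)\approx\delta^k_G(v)\approx v^{(k+1)/k}.$$

**Corollary C.** *Every asymptotic cone of $F_n$ or $T_n$ is contractible.*

By standard properties of $F$ and $T$ [6], a torsion-free combable group can therefore have infinite cohomological dimension, and a combable group can have elements of every finite order.

We do not show that our combings are regular or equivariant, so automaticity remains open. Nor do we claim that the paths are uniform quasi-geodesics, an extra condition imposed in [11].

**Method.** We use a consequence of Guba's length formula [16]: up to a constant factor, distance in $F$ is read off from the cells of a reduced diagram, and a generator changes only boundedly many of them. We go from $g$ to $h$ by sweeping through these cells from left to right.

The intermediate stages of the sweep are forests, which must be reassembled into single trees. Advancing the sweep changes a list of trees at one end, while multiplying by a generator changes it at the other. So we need a bracketing of lists that depends only on the list and changes boundedly under changes at either end. Constructing it (Theorem 4.1) is the main step.

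Several ingredients come from data structures. Double-ended queues are used to maintain several fingers in a search tree in [9]. Our parsing uses the deterministic coin tossing of Cole and Vishkin [8], as in Mehlhorn, Sundar and Uhrig [19]. Spreading expensive updates over time is in the spirit of Kaplan and Tarjan [18]. We use the Dehn function of $F$ to make this spreading independent of history.

## 2. Counting cells

A *chart* is an increasing homeomorphism $x$ from $[0,1]$ onto an interval of $\mathbb R$, called its *support*. We require it to have finitely many pieces of the form $t\mapsto n^kt+c$, where $k\in\mathbb Z$, and where $c$ and the breakpoints lie in $\mathbb Z[1/n]$.

The *children* of $x$ are the charts $t\mapsto x((t+i)/n)$, for $0\le i<n$. Let $N(x)$ be the infinite rooted $n$-ary tree consisting of $x$ and all its descendants. Any $n$ charts with consecutive supports are the children of a unique chart. Replacing them by that chart is a *merge*.

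A *forest* $f$ is a finite sequence of charts with consecutive supports, and $N(f)$ is the union of their trees. If $f$ has $1+m(n-1)$ charts, its *collapse* is the single chart obtained by merging the first $n$ charts $m$ times. Collapsing adds $m$ elements to $N(f)$.

The group $F_n$ consists of the charts with support $[0,1]$. The group $T_n$ consists of the homeomorphisms of $\mathbb R/\mathbb Z$ induced by charts whose support has length $1$. For $g\in T_n$ we take $N(g)$ modulo integer translation of charts. Both groups are of type $\mathrm F_\infty$ [4]. On either group, put
$$d(g,h)=|N(g)\,\triangle\,N(h)|.$$

This metric is left-invariant. The set $N(g)\setminus N(1)$ corresponds to the standard $n$-adic intervals that $g$ does not map affinely onto standard intervals. Thus $d(1,g)$ is the total number of carets in the reduced tree-pair diagram of $g$; compare [2, 12].

In particular $d$ is finite and has finite balls. So $d(1,g)=O(|g|)$, and a bound on $d(g,h)$ gives a bound on $\operatorname{dist}(g,h)$. To prove Theorem A it therefore suffices to find paths starting at $1$ such that
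$$\sigma_g(t)=g\ \text{ for }t\ge C\,d(1,g),\qquad d(\sigma_g(t),\sigma_{g'}(t'))\le C\big(d(g,g')+|t-t'|+1\big).\tag{1}$$

We use two theorems about $F=F_2$.

**(G1)** *The metric $d$ on $F$ is bi-Lipschitz to the word metric.* By [16, Theorem 4], $|g|$ is the number of cells of the canonical diagram plus twice the number of its special vertices. That diagram has at most $d(1,g)$ cells and at most $d(1,g)/2+2$ vertices, so $|g|\le2d(1,g)+4$. See also [5, 13].

**(G2)** *$F$ is finitely presented and has polynomially bounded Dehn function* [17].

We also need an elementary fact. For a finite subset $X$ of a linearly ordered set, let $X_t$ consist of its first $\min(t,|X|)$ elements. Changing one element at a time gives
$$|X_t\triangle X'_{t'}|\le 2|X\triangle X'|+|t-t'|.\tag{2}$$

## 3. Bracketings

A *term* is either empty, a letter, or a formal product $B_1\cdot B_2$ of nonempty terms. The empty term acts as a unit. For a word $w$ with distinct letters, let $\operatorname{Br}(w)$ be the finite set of terms that spell $w$.

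Let $I(B)$ be the set of subterms of $B$ with at least two letters. For any two terms, possibly spelling different words, put
$$\rho(B,B')=|I(B)\triangle I(B')|.$$
This is a pseudometric. Multiplying a term by a letter on either side moves it by at most $1$.

Call a map defined on a subset of $[0,1]^2$ or $[0,1]$ *$(\varepsilon,K)$-continuous* if points at sup-distance at most $\varepsilon$ have images at distance at most $K$.

**Lemma 3.1.** *Let $A\ge2$ be an integer and $w$ a word with distinct letters.*

(a) *If $B_0,B_1\in\operatorname{Br}(w)$ and $\rho(B_0,B_1)\le A+1$, there is a $(1/A,K_0)$-continuous map $[0,1]\to\operatorname{Br}(w)$ from $B_0$ to $B_1$. Here $K_0$ is an absolute constant.*

(b) *Every $(1/A,K)$-continuous map $\gamma:\partial[0,1]^2\to\operatorname{Br}(w)$ has an $(A^{-\kappa},K')$-continuous extension to $[0,1]^2$. Here $\kappa$ and $K'$ depend only on $K$.*

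*Proof.* We may assume $w=e_1\cdots e_r$ is nonempty. We first show that $\operatorname{Br}(w)$ is a 1-Lipschitz retract of $(F,d)$.

Choose a forest $x_1,\dots,x_r$ of binary charts covering $[0,1]$. Substituting $x_j$ for $e_j$ and merges for products defines $\iota:\operatorname{Br}(w)\to F$, with $d(\iota B,\iota B')\le\rho(B,B')$.

Mark a non-dyadic point $p_j$ in the support of each $x_j$. For a binary chart $y$ with children $y^0,y^1$, define a term $\pi(y)$ according to the marked points in its support:

- if there are none, $\pi(y)$ is empty;
- if there is only $p_j$, then $\pi(y)=e_j$;
- otherwise $\pi(y)=\pi(y^0)\cdot\pi(y^1)$.

The recursion terminates because deep descendants have short supports. Clearly $\pi\iota=\mathrm{id}$. For $g\in F$, the set $I(\pi(g))$ consists of the terms $\pi(y)$, where $y\in N(g)$ contains at least two marked points. Hence $\rho(\pi(g),\pi(h))\le d(g,h)$.

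By (G1), it now suffices to prove both statements in $F$ with a word metric. For (a), follow a geodesic.

For (b), include a generator representing the identity, and translate so that $\gamma(0,0)=1$. For a word $u$ in the generators, let $u(i)$ be the value of its prefix of length $\min(i,|u|)$. Sample $\gamma$ at $4A$ equally spaced points, and join consecutive values by words of one fixed length. This gives a null word $u$ of length $O(A)$ such that $\gamma$ is boundedly close to the loop $\theta\mapsto u(\lfloor |u|\theta\rfloor)$, $0\le\theta\le1$.

By (G2) and van Kampen's lemma, $u$ is freely equal to a product of polynomially many conjugates of relators, with conjugators of polynomial length. So there are words $u=u_0,u_1,\dots,u_M$, with $u_M$ empty, each obtained from the previous one by inserting or deleting a relator or an inverse pair. Moreover $M$ and all $|u_j|$ are at most some $L=A^{O(1)}$. The distance between $u_j(i)$ and $u_{j+1}(i)$ is uniformly bounded.

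Run through the loops $\theta\mapsto u(\lfloor\lambda\theta\rfloor)$ for $\lambda=|u|,\dots,L$, and then through the loops $\theta\mapsto u_j(\lfloor L\theta\rfloor)$ for $j=0,\dots,M$. This defines an $(A^{-O(1)},O(1))$-continuous map on a cylinder, constant on its far end.

Identify the cylinder with a fixed collar of $\partial[0,1]^2$ by a bi-Lipschitz map, and extend by the constant value inside. Finally reset the boundary values to $\gamma$, which is a bounded change. ∎

For a nonempty word $w$, let ${}^-w$ and $w^-$ be the words obtained by deleting its first and last letter respectively. Let $\mathcal W$ be a set of words with distinct letters, closed under these deletions. An *$A$-rule* on $\mathcal W$ is a choice of $B(w)\in\operatorname{Br}(w)$ for all $w\in\mathcal W$ such that
$$\rho(B(w),B({}^-w))\le A,\qquad\rho(B(w),B(w^-))\le A.$$

The next lemma replaces each update by many bounded updates, in such a way that the two ends can proceed independently. It is essential that $K_1$ does not depend on $A$.

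**Lemma 3.2.** *There are absolute integer constants $K_1\ge2$ and $\kappa$ with the following property. If $\mathcal W$ has an $A$-rule, where $A\ge2$ is an integer, then there are $(A^{-\kappa},K_1)$-continuous maps $G_w:[0,1]^2\to\operatorname{Br}(w)$, for $w\in\mathcal W$, such that*
$$\rho\big(G_w(0,t),G_{{}^-w}(1,t)\big)\le K_1,\qquad\rho\big(G_w(s,0),G_{w^-}(s,1)\big)\le K_1\tag{3}$$
*whenever $w$ has at least three letters.*

*Proof.* Let $w$ have first letter $e$ and last letter $f$. By Lemma 3.1(a), choose once and for all $(1/A,K_0)$-continuous paths $E_w$ from $e\cdot B({}^-w)$ to $B(w)$, and $E'_w$ from $B(w^-)\cdot f$ to $B(w)$.

If $w$ has at most one letter, let $G_w$ be constant. Otherwise prescribe
$$G_w(s,1)=E_w(s),\qquad G_w(1,t)=E'_w(t),$$
$$G_w(s,0)=E_{w^-}(s)\cdot f,\qquad G_w(0,t)=e\cdot E'_{{}^-w}(t).$$
These prescriptions agree at three corners. At $(0,0)$ they give $(e\cdot Z)\cdot f$ and $e\cdot(Z\cdot f)$, where $Z=B({}^-w^-)$. Those two terms are at distance at most $4$, and we choose either one.

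The boundary map is thus $(1/A,K)$-continuous for an absolute $K$. Extend it by Lemma 3.1(b). The prescriptions show that both distances in (3) are at most $5$. ∎

## 4. A canonical double-ended queue

**Theorem 4.1.** *Let $\Gamma$ be a directed graph with no directed cycles, no multiple edges, and out-degrees at most $n$. Regard its finite directed paths as words in the edges. Then the set of these paths has a $K$-rule, where $K$ depends only on $n$.*

### Step 1: local parsing

Define
$$L_0=1,\qquad m_k=\lceil\log_2(2(n+2)L_k)\rceil,\qquad b_k=4m_k,\qquad L_{k+1}=b_kL_k.$$
Then $m_{k+1}\le m_k+3+\log_2m_k\le(\sqrt{m_k}+2)^2$, so
$$b_k=O((k+1)^2).\tag{4}$$

A *$k$-chain* is a possibly empty sequence of vertices $v_0,\dots,v_r$, each reached from the previous one by a directed path of length between $1$ and $L_k$. We regard it as a word whose letters are the pairs $(v_{i-1},v_i)$. These letters are distinct because $\Gamma$ is acyclic. The 0-chains are the directed paths. A *subchain* is a consecutive subsequence.

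Join two distinct vertices if one reaches the other in at most $L_k$ steps. Each vertex reaches fewer than $2n^{L_k}$ others in that many steps. So every finite subgraph of the resulting graph has a vertex of degree less than $4n^{L_k}$. By greedy colouring and compactness, the graph has a proper colouring with $4n^{L_k}$ colours. Fix one, $\chi_k$, with values in binary strings of length $(n+2)L_k$.

For distinct binary strings $a,b$ of equal length, let $\varphi(a,b)=(i,a_i)$, where $i$ is the first position at which they differ. If $a\ne b$ and $b\ne c$, then $\varphi(a,b)\ne\varphi(b,c)$.

Apply $\varphi$ to consecutive $\chi_k$-colours along a $k$-chain. Encode the results by $m_k$ bits, and apply $\varphi$ again. This produces numbers $c_0,\dots,c_{r-2}\in\{1,\dots,2m_k\}$ with $c_i\ne c_{i+1}$, where $c_i$ depends only on $v_i,v_{i+1},v_{i+2}$.

*Select* $v_i$ if $1\le i\le r-3$ and $c_{i-1}<c_i>c_{i+1}$. The selection has three properties.

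- **(S1)** A vertex $v_i$ is selected in a subchain exactly when it is selected in the whole chain and the subchain contains $v_{i-1},\dots,v_{i+3}$.
- **(S2)** No two consecutive vertices are selected.
- **(S3)** The selected vertices cut the chain into pieces of at most $b_k$ letters, including the end pieces.

For (S3), note that a stretch of the $c_i$ with no interior local maximum first decreases and then increases. It therefore has at most $4m_k-1$ entries.

By (S3), the selected vertices form a $(k+1)$-chain. Iterating from a $k$-chain $w$ gives chains $w=w_k,w_{k+1},w_{k+2},\dots$. By (S1), deleting an end vertex of $w$ deletes at most the corresponding end vertex of each $w_i$.

Number the positions of $w$ by $0,\dots,r$. For $l\ge k$, each vertex $v$ of $w_l$ has an interval of positions $[\lambda_l(v),\mu_l(v)]$ with the following properties.

- **(S4)** For a subchain $u$ of $w$, the chain $u_l$ consists of those $v\in w_l$ whose interval lies in $u$. From one vertex of $w_l$ to the next, both $\lambda_l$ and $\mu_l$ increase by at least $2^{l-k}$.

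For $l=k$, take the position of $v$ itself. If $v$ is the $i$-th vertex $y_i$ of $w_l$ and is selected, put $\lambda_{l+1}(v)=\lambda_l(y_{i-1})$ and $\mu_{l+1}(v)=\mu_l(y_{i+3})$. Then (S4) follows by induction from (S1) and (S2).

### Step 2: passing a rule to a lower level

Let $\mathcal W(k,R)$ be the set of $k$-chains with fewer than $R$ letters.

**Lemma 4.2.** *Let $k<l$ and $q=2^{l-k}$. Suppose $\mathcal W(l,R)$ has an $A$-rule, where $A\ge2$ is an integer and $q-1\ge A^\kappa$. Then $\mathcal W(k,qR)$ has a $(K_1+5S)$-rule, where $S=\sum_{i<l}b_i$.*

*Proof.* Take the maps $G$ of Lemma 3.2 for $\mathcal W(l,R)$. Let $w\in\mathcal W(k,qR)$ have $r$ letters. By (S2), $w_l\in\mathcal W(l,R)$.

*Construction.* Assign a term to every letter of $w_k,\dots,w_l$. A letter of $w_k$ is its own term. A letter of $w_{i+1}$ spans at most $b_i$ letters of $w_i$, and its term is the product of their terms, bracketed from the right.

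For $k\le i<l$, call a letter of $w_i$ *loose* if no letter of $w_{i+1}$ spans it. By (S3), there are at most $2S$ loose letters in all. The terms of the loose letters and of the letters of $w_l$ partition $w$ into segments. The segments coming from $w_l$ are consecutive.

If $w_l$ has a vertex, let $v$ and $v'$ be its first and last vertices, and set
$$\alpha=\lambda_l(v),\qquad\beta=r-\mu_l(v'),\qquad s=\min\Big(1,\frac\alpha{q-1}\Big),\qquad t=\min\Big(1,\frac\beta{q-1}\Big).$$
Thus $\alpha$ and $\beta$ count how many deletions can be made at each end of $w$ without changing $w_l$. Put $H(w)=G_{w_l}(s,t)$. If $w_l$ has no vertex, let $H(w)$ be empty.

In $H(w)$, replace each letter by its term. Multiply the result and the terms of the loose letters in their left-to-right order, bracketing from the right. This defines $B(w)\in\operatorname{Br}(w)$.

*Estimate.* Let $w'={}^-w$. The set $I(B(w))$ has three parts.

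1. Subterms created when assigning terms to letters. Each $w'_i$ lacks at most one letter of $w_i$, and common letters have the same terms. So this part changes by at most $S$ elements when we pass to $w'$.
2. Subterms created in the final product. There are at most $2S$ of these for each of $w$ and $w'$.
3. The images of the elements of $I(H(w))$ under substitution. The substitutions for $w$ and $w'$ agree on common letters, so this part changes by at most $\rho(H(w),H(w'))$ elements.

Hence $\rho(B(w),B(w'))\le5S+\rho(H(w),H(w'))$. It remains to bound the last distance by $K_1$.

If $w_l$ has at most two letters, that distance is at most $2$. Otherwise $w_l$ and $w'_l$ have the same last vertex, so $\beta$ and $t$ are unchanged. There are two cases.

- If $\alpha>0$, then $w'_l=w_l$ and $\alpha$ decreases by $1$. So $s$ changes by at most $1/(q-1)\le A^{-\kappa}$, and the continuity of $G_{w_l}$ gives the bound.
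- If $\alpha=0$, then $s=0$ and $w'_l={}^-(w_l)$. By (S4), the new value of $\alpha$ is at least $q-1$, so the new value of $s$ is $1$. Now (3) gives the bound.

The argument for $w^-$ is the same, with $\beta,t,\mu_l$ in place of $\alpha,s,\lambda_l$. ∎

### Step 3: choosing the levels

For a large integer $h$, put
$$k_j=hj^2,\qquad A_j=K_1+5\sum_{i<k_{j+1}}b_i.$$
By (4), $A_{j+1}=O(h^3(j+2)^6)$, whereas $k_{j+1}-k_j=h(2j+1)$. We can therefore fix $h$, depending only on $n$, such that
$$2^{k_{j+1}-k_j}-1\ge A_{j+1}^\kappa\qquad\text{for all }j\ge0.$$

Fix $J$. Chains in $\mathcal W(k_J,1)$ have no letters, so this set has an $A_J$-rule. Apply Lemma 4.2 for $j=J-1,\dots,0$ in turn. It gives an $A_j$-rule on $\mathcal W(k_j,2^{k_J-k_j})$.

In particular, the paths with fewer than $2^{k_J}$ edges have an $A_0$-rule, and $A_0$ does not depend on $J$. Each path has finitely many bracketings, so compactness gives an $A_0$-rule on all finite paths. This proves Theorem 4.1. ∎

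## 5. The combing of $F_n$

From now on, $O(\cdot)$ hides constants independent of the group elements and times involved.

### Packing forests

Let $\Gamma$ be the graph of all charts, with an edge from each chart to each of its children. It satisfies the hypotheses of Theorem 4.1. Fix a $K$-rule $B$ for it.

We identify a directed path with its vertex set. There is at most one directed path between two charts, so two paths intersect in a common subpath, possibly empty. Deleting and adding end vertices one at a time gives
$$\rho(B(p),B(p'))\le K\,|p\triangle p'|.$$

To an edge $(y,y')$ attach the forest of children of $y$ lying to the left of $y'$. It has at most $n-1$ charts. Concatenating these forests along a path $p$ gives the *left forest* of $p$. The *right forest* is defined from the children to the right, concatenated in reverse order.

We *pack* the left forest by evaluating $B(p)$. The value of a letter is its attached forest. The value of a product is the concatenation of the two values, with the first $n$ charts merged if there are at least $n$. Every value has at most $n-1$ charts. Pack the right forest in the same way, concatenating in reverse order.

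Let $M^{L}(p)$ and $M^{R}(p)$ be the sets of charts created by the merges. Each element of $I(B(p))$ creates at most one chart on each side, and that chart depends only on the subterm. Therefore
$$|M^L(p)\triangle M^L(p')|\le K|p\triangle p'|,\qquad|M^R(p)\triangle M^R(p')|\le K|p\triangle p'|.\tag{5}$$

### The sweep

For $g,h\in F_n$, put
$$P=N(g)\setminus N(h),\qquad Q=N(h)\setminus N(g),\qquad Y=N(g)\cap N(h).$$
The finite sets $P$ and $Q$ are closed under taking ancestors in $N(g)$ and $N(h)$ respectively. The set $Y$ is closed under taking descendants. Call its maximal elements, those with no proper ancestor in $Y$, the *leaves*. They form a forest covering $[0,1]$.

Each chart in $P$ or $Q$, with support $[a,b]$, has two *events*: an *opening* at position $a$ and a *closing* at position $b$. Formally, an event records the chart, the side ($P$ or $Q$), and whether it is an opening or a closing.

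Fix a linear order on all possible events, independent of $g$ and $h$, as follows.

1. Order first by position.
2. At the same position, put closings before openings.
3. Order closings at the same position by increasing length of support, and openings by decreasing length.
4. Break the remaining ties in any fixed way.

In either tree, an ancestor opens before its descendants and closes after them. Of two charts whose supports have disjoint interiors, the left one closes before the right one opens.

The pair $(g,h)$ has $2d(g,h)$ events. Let $E_t$ consist of the first $t$ of them, or all of them if $t$ is larger. At time $t$, call a chart of $P\cup Q$ *waiting*, *open* or *closed* if respectively zero, one or two of its events lie in $E_t$.

The open charts of $P$ form a path $p_t$ starting at $g$, and those of $Q$ form a path $q_t$ starting at $h$. Either path may be empty. Put
$$U_t=Y\cup\{\text{waiting charts of }P\}\cup\{\text{closed charts of }Q\}.$$

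**Lemma 5.1.** *We have $U_t=N(f_t)$ for a forest $f_t$ covering $[0,1]$. This forest consists of the left forest of $q_t$, then at most $2n$ charts, then the right forest of $p_t$.*

*Proof.* Let $c$ be the position of the last event in $E_t$, with $c=0$ if $E_t$ is empty. Then $c$ is an endpoint of a leaf. Closed charts are supported in $[0,c]$, waiting charts are supported in $[c,1]$, and the support of every open chart contains $c$.

The set $U_t$ contains $Y$ and is closed under taking descendants. Each of its elements is supported in $[0,c]$ or in $[c,1]$. Those of the first kind lie in $N(h)$, and those of the second kind lie in $N(g)$. So the maximal elements of $U_t$ form a forest $f_t$ covering $[0,1]$.

Let $x\ne h$ be a member of $f_t$ supported in $[0,c]$, and let $y$ be its parent in $N(h)$. Since $y\notin U_t$, it lies in $Q$ and is not closed. It is not waiting, since its left endpoint is less than $c$. Hence $y\in q_t$. If $y$ has an open child $y'$, then $x$ lies to the left of $y'$, because the support of $y'$ contains $c$. So $x$ either belongs to the left forest of $q_t$ or is a child of the last vertex of $q_t$.

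Conversely, a member of the left forest of $q_t$ is supported in $[0,c]$ and is closed or lies in $Y$. All its proper ancestors in $N(h)$ are open, so it belongs to $f_t$. Thus the part of $f_t$ in $[0,c]$ is the left forest of $q_t$ followed by at most $n$ charts.

Similarly, let $x\ne g$ be a member of $f_t$ supported in $[c,1]$. Its parent in $N(g)$ lies in $P$ and is neither waiting nor closed, and $x$ lies to the right of any open sibling. Conversely, every member of the right forest of $p_t$ is waiting or lies in $Y$, and so belongs to $f_t$. Thus the part of $f_t$ in $[c,1]$ is at most $n$ charts followed by the right forest of $p_t$. ∎

In $f_t$, pack the left forest of $q_t$ and the right forest of $p_t$. The result has fewer than $4n$ charts. Their number is $1$ modulo $n-1$, since both this forest and $g$ are obtained from the leaves by merges. Let $\sigma_{g,h}(t)\in F_n$ be its collapse. Then
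$$N(\sigma_{g,h}(t))=U_t\cup M^L(q_t)\cup M^R(p_t)\cup Z_t,\qquad|Z_t|\le4n.\tag{6}$$
Also $\sigma_{g,h}(0)=g$, and $\sigma_{g,h}(t)=h$ for $t\ge2d(g,h)$.

### Fellow travelling

Take a second pair $(g',h')$ and a time $t'$, and use primes for the associated objects. Put
$$D=d(g,g')+d(h,h')+|t-t'|.$$
Each of $P\triangle P'$, $Q\triangle Q'$ and $Y\triangle Y'$ has at most $D$ elements. So the two full sets of events differ in at most $4D$ elements. Both sets carry the same fixed order, so (2) gives $|E_t\triangle E'_{t'}|\le9D$.

It follows from the definitions that $U_t\triangle U'_{t'}$, $p_t\triangle p'_{t'}$ and $q_t\triangle q'_{t'}$ each have $O(D)$ elements. By (5) and (6),
$$d\big(\sigma_{g,h}(t),\sigma_{g',h'}(t')\big)=O\big(d(g,g')+d(h,h')+|t-t'|+1\big).\tag{7}$$
The paths $\sigma_{1,h}$ therefore satisfy (1). This proves Theorem A for $F_n$.

## 6. The combing of $T_n$

We deform $T_n$ onto $F_n$, the stabiliser of $0$.

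Lift $h\in T_n$ to a chart $\tilde h$ with support $[a,a+1]$, where $-1<a\le0$. Let $p(h)$ be the set of charts in $N(\tilde h)$ whose support contains $0$ in its interior. It is a possibly empty path starting at $\tilde h$. It is finite because $\tilde h^{-1}(0)\in\mathbb Z[1/n]$.

No nonzero integer is interior to the support of such a lift. So if an integer translate of $x\in p(h)$ lies in $N(\tilde h')$, that translate is $x$ itself. Therefore
$$|p(h)\triangle p(h')|\le d(h,h').\tag{8}$$

Let $m(h)=|p(h)|$, and let $p_t(h)$ consist of the first $\min(t,m(h))$ vertices of $p(h)$. Order all charts so that longer supports come first. Then (2) and (8) give
$$|p_t(h)\triangle p_{t'}(h')|\le2d(h,h')+|t-t'|.$$

We have $N(\tilde h)\setminus p_t(h)=N(f)$ for a forest $f$. If $p_t(h)$ is empty, then $f$ is just $\tilde h$. Otherwise $f$ consists of the left forest of $p_t(h)$, the $n$ children of its last vertex, and its right forest.

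Pack the left and right forests to get a forest $f_t(h)$ with at most $3n$ charts. Its collapse defines $\tau_h(t)\in T_n$, and $\tau_h(0)=h$. We have
$$N(f_t(h))=\big(N(\tilde h)\setminus p_t(h)\big)\cup M^L(p_t(h))\cup M^R(p_t(h)).$$
Reduction modulo integer translations is injective on $N(\tilde h)$. Reducing and applying (5) gives
$$d(\tau_h(t),\tau_{h'}(t'))=O\big(d(h,h')+|t-t'|+1\big).\tag{9}$$

At $t=m(h)$, no chart of $f_t(h)$ has $0$ in the interior of its support. Translate the charts lying to the left of $0$ by $1$, and move them to the end of the forest. The result covers $[0,1]$. Let $r(h)\in F_n$ be its collapse. Then $r(1)=1$ and
$$d\big(r(h),\tau_h(m(h))\big)\le6n.$$
By (8) and (9), $d(r(h),r(h'))=O(d(h,h'))$.

Put $\ell(h)=2d(1,r(h))$ and define
$$\sigma_h(t)=\begin{cases}\sigma_{1,r(h)}(t),&t\le\ell(h),\\[2pt] \tau_h\big(\max\{0,\ \ell(h)+m(h)+1-t\}\big),&t>\ell(h).\end{cases}$$
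This path runs from $1$ to $h$, and its steps are bounded, including the step at the junction. The functions $\ell$ and $m$ are Lipschitz for $d$ and vanish at $1$. So the path reaches $h$ in time $O(d(1,h))$.

Now compare $\sigma_h(t)$ with $\sigma_{h'}(t)$. If both are given by the same line of the definition, (7) or (9) bounds their distance by $O(d(h,h')+1)$. Otherwise $t$ is within $O(d(h,h'))$ of both junction times. The two points are then within $O(d(h,h'))$ of $r(h)$ and $r(h')$, and the same bound follows.

Thus (1) holds, and Theorem A is proved. ∎

## 7. Asymptotic cones and filling functions

**Proof of Corollary C.** By homogeneity we may base the cone at $1$. If a point $x$ is represented by a sequence $(g_i)$, let $H(x,\theta)$ be represented by $\big(\sigma_{g_i}(\lfloor\theta K|g_i|\rfloor)\big)$, for $0\le\theta\le1$. Writing $|x|$ for the distance to the base point, we get
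$$\operatorname{dist}(H(x,\theta),H(y,\theta'))\le K\operatorname{dist}(x,y)+K^2\big|\theta|x|-\theta'|y|\big|.$$
So $H$ is a well-defined homotopy from a constant map to the identity. ∎

**Proof of Theorem B.** Fix $k$. Since $G$ is of type $\mathrm F_\infty$, it acts freely and cocompactly on a $k$-connected, locally finite simplicial complex $X$. We use the edge metric on vertices. Write $\|c\|$ for the mass ($\ell^1$-norm) of an integral chain, and $\operatorname{Fill}(z)$ for the least mass of a filling of a cycle $z$. Constants may depend on $X$.

*Cone inequality* (compare [11, Chapter 10]). We claim that a $j$-cycle $z$ with $1\le j\le k$, supported in a ball of radius $R\ge1$, satisfies
$$\operatorname{Fill}(z)=O(R\,\|z\|).\tag{10}$$

By cocompactness we may centre the ball at a fixed vertex $o$. The combing gives a Lipschitz map $\Phi:X^{(0)}\times\mathbb N\to X^{(0)}$ with $\Phi(x,0)=o$, and with $\Phi(x,t)=x$ whenever $t\ge C(\operatorname{dist}(o,x)+1)$.

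Extend $\Phi$, by induction on dimension up to $k+1$, to a chain map from $X\times[0,\infty)$ to $X$. We can send each cell to a chain of bounded mass lying boundedly near the images of its vertices. This is possible because $X$ is $k$-connected and has only finitely many orbits of cycles of bounded mass and diameter.

In doing so, send positive-dimensional cells of $X\times\{0\}$ to zero. Send $\Delta\times\{t\}$ to $\Delta$ when every vertex of the simplex $\Delta$ satisfies the inequality above. Then $\Phi(z\times[0,T])$ fills $\pm z$ for some $T=O(R)$, which proves (10).

*Upper bound.* We give a simplicial version of the argument of Gromov [15] and Wenger [21]. We show by induction on $j\le k$ that
$$\operatorname{Fill}(z)\le D_j\|z\|^{(j+1)/j}$$
for all $j$-cycles $z$. For $j=1$, decompose $z$ into loops and apply (10) to each.

Let $j\ge2$. For a $j$-chain $c$ and a vertex $x$ of its support, let $c_r$ be the part of $c$ on simplices having a vertex within distance $r$ of $x$. Put $V(r)=\|c_r\|$, so that $V(0)\ge1$. If the support of $\partial c$ has no vertex within distance $r+1$ of $x$, then
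$$\|\partial c_r\|\le(j+1)\big(V(r+1)-V(r)\big).\tag{11}$$
Indeed, every simplex of $c$ containing a face that occurs in $\partial c_r$ belongs to $c_{r+1}$. So that face is cancelled by $\partial(c_{r+1}-c_r)$.

We also use the following growth estimate, for fixed $\varepsilon>0$:
$$V(i+1)-V(i)\ge\varepsilon V(i)^{(j-1)/j}\ \text{ for all }i<r\quad\Longrightarrow\quad r+1=O\big(V(r)^{1/j}\big).\tag{12}$$
It holds because $V^{1/j}$ then increases by a definite amount at each step.

Now take $c=z$, a nonzero cycle. Let $r\ge0$ be least such that
$$D_{j-1}\|\partial z_r\|^{j/(j-1)}\le\|z_r\|/2,$$
and put $\nu=\|z_r\|$. Such an $r$ exists because $z_r=z$ for large $r$. By the minimality of $r$, (11) and (12), we have $r+1=O(\nu^{1/j})$.

Let $u$ be a filling of $\partial z_r$ of least mass. By induction, $\|u\|\le\nu/2$. If $u\ne0$, take a vertex of its support, at distance $R$ from the support of $\partial z_r$, and form the chains $u_i$ about that vertex. Minimality of $u$ gives
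$$\|u_i\|\le D_{j-1}\|\partial u_i\|^{j/(j-1)}.$$
Applying (11) for $i+1<R$, and then (12), gives $R=O(\nu^{1/j})$.

The cycle $z'=z_r-u$ thus has mass at most $3\nu/2$ and lies in a ball of radius $O(\nu^{1/j})$. By (10),
$$\operatorname{Fill}(z')=O(\nu^{(j+1)/j}),\qquad\text{while}\qquad\|z-z'\|\le\|z\|-\nu/2.$$
Repeat the argument with $z-z'$. The process terminates, and the successive values of $\nu$ sum to at most $2\|z\|$. Adding the fillings completes the induction.

Hence $\mathrm{FV}^{k+1}_G(v)\preccurlyeq v^{(k+1)/k}$. For $k\ge2$ one has $\delta^k_G\preccurlyeq\mathrm{FV}^{k+1}_G$ (see [22] and [20, §1]). For $k=1$, combing the vertices of a loop of length $v$ fills it by a grid of $O(v^2)$ loops of bounded length.

*Lower bound.* Choose disjoint standard intervals $J_0,\dots,J_k\subset(0,1)$, with left endpoints $x_0,\dots,x_k$. Choose $a_i\in F_n$, equal to the identity outside $J_i$, with right slope $1/n$ at $x_i$. These elements commute.

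Define $\beta:G\to\mathbb Z^{k+1}$ by letting $\beta_i(g)$ be the base-$n$ logarithm of the right slope of $g^{-1}$ at $x_i$. By the chain rule $\beta$ is Lipschitz, and
$$\beta(a_0^{m_0}\cdots a_k^{m_k})=(m_0,\dots,m_k).$$

Identify $G$ with a vertex orbit in $X$. Extend $\beta$ to the other vertices using nearest orbit points, and then affinely over simplices. Extend the homomorphism $\mathbb Z^{k+1}\to G$ to an equivariant cellular map $f$ from the $k$-skeleton of the cubical lattice into $X$. Then $\beta f$ is boundedly close to the inclusion.

The sphere $f(\partial[0,R]^{k+1})$ has volume $O(R^k)$. By degree, the $\beta$-image of any filling of it, by a chain or by a ball, covers the cube apart from a bounded neighbourhood of its boundary. The image of each simplex has bounded volume. So for large $R$ every filling has volume at least a constant times $R^{k+1}$. This gives both lower bounds. ∎
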